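\documentclass[12pt,oneside]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}

\begin{document}

\title{Semistable reduction of rigid spaces up to homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the semistable reduction conjecture over a $p$-adic field holds up to homotopy, in every dimension and for every $p$. After a finite extension of the base field, any smooth quasi-compact and quasi-separated rigid space is the base of an iterated polydisc bundle whose total space is an affinoid with strictly semistable reduction. As an application, every de Rham local system becomes semistable after a pullback which is fully faithful on local systems.
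\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$, and let $X$ be a smooth rigid space over $K$. The de Rham condition for a $\mathbf{Z}_p$-local system on $X$ involves only $X$. The crystalline and semistable conditions, on the other hand, are formulated on a smooth or semistable formal model of $X$. The same is true of their prismatic descriptions, and of the purity theorems which reduce these conditions to the generic points of the special fiber (see \cite{moon} for Tsuji's crystalline purity theorem and its prismatic proof, and \cite{dlms} for the semistable case). To apply this theory to a general $X$, one is led to the following question.

\begin{ques} \label{ques:main}
Suppose $X$ is quasi-compact and quasi-separated. Does $X$ have a semistable formal model after a finite extension of $K$?
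\end{ques}

\noindent The semistable reduction conjecture predicts a positive answer; see \cite[\S 1.2]{zavyalov}, and \cite[Ques.~4]{dmy} for projective varieties. It is classical for curves (\cite{bl-stable}), and is open in general. The available substitutes replace $X$ by a covering, namely an alteration when $X$ is algebraic (\cite{dejong}) or an \'etale covering (\cite{hartl}, \cite{temkin-altered}, \cite{zavyalov}). Such a covering changes the cohomology of $X$ and creates new morphisms between local systems.

We show that $X$ can instead be replaced by a space which is homotopy equivalent to it. Write $\bB^r$ for the closed unit polydisc. We call a morphism $X' \rightarrow X$ a \textit{polydisc bundle} if, \'etale locally on $X$, it is isomorphic to a projection $X \times \bB^r \rightarrow X$.

\begin{thm} \label{thm:main}
Let $X$ be a smooth quasi-compact and quasi-separated rigid space over $K$, and let $\fX$ be a formal model of $X$. Then there exist a finite extension $K'/K$, an integer $r$, and an affinoid open subspace $X' \subset X_{K'} \times \bB^r$ with the following properties.
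\begin{enumerate}
\item The projection $X' \rightarrow X_{K'}$ is a composite of three polydisc bundles.
\item $X'$ has a strictly semistable formal model $\fX'$ over $\cO_{K'}$, and the projection extends to a morphism $\fX' \rightarrow \fX$.
\end{enumerate}
\end{thm}

\noindent There is no restriction on $p$ or on the dimension. The space $X$ may be proper, and it need not be algebraic.

\begin{rem}
Let $C$ be a completed algebraic closure of $K$. By the homotopy invariance of \'etale cohomology (\cite[\S 6]{djvdp}), property (1) gives Galois equivariant isomorphisms
\[
R\Gamma(X_C, \mathbf{Z}/n) \stackrel{\cong}{\rightarrow} R\Gamma(X'_C, \mathbf{Z}/n)
\]
for all $n$ prime to $p$. It also implies that $X'$ and $X_{K'}$ have the same \'etale motive in the sense of \cite{ayoub}. Thus these invariants of $X$ are those of a single strictly semistable formal scheme. By comparison, for algebraic $X$, de Jong's theorem realizes the rational cohomology as a direct summand of the cohomology of a semistable scheme. Gabber's refinement (\cite[Exp.~X]{ilo}) does this integrally, one prime $\ell \neq p$ at a time.

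Theorem~\ref{thm:main} does not answer Question~\ref{ques:main} for $X$ itself. The dimension of $X'$ is larger than that of $X$, and the last of the three bundles is only trivialized by a finite \'etale covering.
\end{rem}

The same construction gives a form of the relative $p$-adic monodromy theorem in which no covering of $X$ appears.

\begin{thm} \label{thm:monodromy}
Let $X$ and $\fX$ be as above, and let $\bL$ be a de Rham $\mathbf{Z}_p$-local system on $X$. Then $K'$, $X'$ and $\fX'$ in Theorem~\ref{thm:main} can be chosen so that the following hold.
\begin{enumerate}
\item For every classical point $x \in X'$, the Galois representation $\bL_x$ becomes semistable over a tamely ramified extension of the residue field of $x$.
\item There is an open formal subscheme $\fU \subset \fX'$ whose generic fiber $U$ surjects onto $X_{K'}$, such that pullback of $\mathbf{Z}_p$-local systems from $X_{K'}$ to $U$ is fully faithful and $\bL|_U$ is semistable. In particular, $\bL|_U$ comes from an analytic log prismatic $F$-crystal on $\fU$.
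\end{enumerate}
\end{thm}

\begin{rem}
Liu and Zhu asked whether a de Rham local system becomes pointwise semistable on a finite \'etale covering (\cite[Rem.~1.4]{liu-zhu}). Diao, Moon and Yao obtained semistability on a finite ramified covering when $X$ is a projective curve (\cite{dmy}), and Du obtained it \'etale locally in all dimensions (\cite{du}). Du's theorem is an input to Theorem~\ref{thm:monodromy}.
\end{rem}

The proof of Theorem~\ref{thm:main} has two parts. In the first, we use two polydisc bundles to reach a quotient $Y/G$, where $Y$ has a log smooth model on which the finite group $G$ acts, freely on the generic fiber. This part adapts known techniques: the device of Jouanolou and Thomason (\cite[Prop.~4.4]{weibel}), tubular neighborhoods, and de Jong's fibrations by curves in the form developed by Temkin and Zavyalov. The coverings come from perturbing polynomials in $T^{p^b}$, in the spirit of Abhyankar's trick (cf. \cite{achinger}).

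The quotient of the model by $G$ has wild quotient singularities, which one does not know how to resolve in general. The main point, and the second part of the proof, is that a third polydisc bundle removes them. Its points are the integral functions on $Y$ whose trace is congruent to $1$. As in Noether's trace criterion for tame ramification, all inertia groups on this bundle are tame, so Gabber's modification theorem applies.\\

\noindent \textbf{Notation.} Let $\cO_K$ be the ring of integers of $K$, and fix a uniformizer $\pi$. Rigid spaces are regarded as adic spaces. For a point $x$, we write $\mathcal{H}(x)$ for its completed residue field, equipped with the rank one absolute value. Formal models are flat and topologically of finite type. The subscripts $K$ and $k$ denote generic and special fibers of schemes, and $\fX_{\eta}$ denotes the generic fiber of a formal scheme $\fX$. A scheme or formal scheme over $\cO_K$ is \textit{strictly semistable} if Zariski locally it is \'etale over $\cO_K[t_1, \ldots, t_d]/(t_1 \cdots t_m - \pi)$, or over the completion of this ring, for some $1 \leq m \leq d$. Torsors under finite groups need not be connected.

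\section{Stable modifications \& tame quotients} \label{sec:prelim}

In this section, we fix some terminology and recall the results on integral models which we will use.

\begin{defn} \hfill
\begin{itemize}
\item A \textit{model} is a flat quasi-projective $\cO_K$-scheme $S$ such that $S_K$ is smooth. We write $S^{\rig}$ for the generic fiber of its $\pi$-adic completion. It is a quasi-compact open subspace of $S_K^{\an}$.
\item A \textit{modification} is a projective morphism of models $S' \rightarrow S$ such that $S'_K \rightarrow S_K$ is an isomorphism.
\item To \textit{shrink} an affine model $S$ is to invert an element of $1 + \pi\cO(S)$. Schemes over $S$ are then replaced by their base changes.
\item Let $G$ be a finite group. A \textit{free $G$-cover} is a finite morphism of affine models $Y \rightarrow S$ with an action of $G$ on $Y$ over $S$, such that $Y_K \rightarrow S_K$ is a $G$-torsor and $\cO(Y)$ is a free $\cO(S)$-module.
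\item A model $S$ is \textit{log smooth} if $\cO_S \cap \cO_S[\pi^{-1}]^{\times}$ is an fs log structure on $S_{\text{\'et}}$ which is log smooth over $\cO_K$ with its standard log structure.
\end{itemize}
\end{defn}

Modifications and shrinking do not change $S^{\rig}$. The normalization of a model is a modification, and a log smooth model is log regular and hence normal.

An admissible formal blow-up of the completion of $S$ is the completion of a modification, since its center is defined modulo a power of $\pi$. Raynaud's theory (\cite[\S 4]{bl-formal}) therefore gives the following. Suppose we are given finitely many quasi-compact open subspaces of $S^{\rig}$ and a morphism $S^{\rig} \rightarrow \fX_{\eta}$. Then, after a modification of $S$, the subspaces are generic fibers of open formal subschemes, and the morphism extends to a morphism from the completion of $S$ to $\fX$.

\begin{defn}[cf. \cite{temkin-stable}, {\cite[\S 2]{zavyalov}}]
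A \textit{relative curve} is a flat morphism of models $\mathcal{C} \rightarrow B$ which is smooth over $B_K$ and whose non-empty fibers have pure dimension $1$. A \textit{stable modification} of it is a proper morphism $\mathcal{C}' \rightarrow \mathcal{C}$ such that
\begin{itemize}
\item $\mathcal{C}'_K \rightarrow \mathcal{C}_K$ is an isomorphism;
\item $\mathcal{C}' \rightarrow B$ is flat, and its geometric fibers are curves with at worst nodes;
\item in each geometric fiber, every smooth rational component contracted in $\mathcal{C}$ meets the other components in at least three points.
\end{itemize}
\end{defn}

Relative curves need not be proper. Both notions are preserved by base change along any morphism of models $B' \rightarrow B$.

\begin{thm}[Temkin] \label{thm:temkin}
Let $\mathcal{C} \rightarrow B$ be a relative curve.
\begin{enumerate}
\item \textup{(\cite[Thm.~1.2]{temkin-stable})} If $B$ is normal, then any two stable modifications of $\mathcal{C}$ are uniquely isomorphic over $\mathcal{C}$.
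\item \textup{(\cite[Thm.~2.3.3]{temkin-rz}, in the form of \cite[Thm.~1.1]{zavyalov})} There exist a modification $B' \rightarrow B$, a finite open covering $B' = \bigcup_i V_i$, and finite faithfully flat morphisms $W_i \rightarrow V_i$ which are \'etale on generic fibers, such that each $\mathcal{C} \times_B W_i$ has a stable modification.
\end{enumerate}
\end{thm}

The following properties are standard.

\begin{lem} \label{lem:stable}
Let $\mathcal{C}' \rightarrow \mathcal{C}$ be a stable modification of a relative curve over $B$.
\begin{enumerate}
\item The dualizing sheaf $\omega_{\mathcal{C}'/B}$ is ample relative to $\mathcal{C}$. In particular, $\mathcal{C}' \rightarrow \mathcal{C}$ is projective.
\item If $B$ is log smooth, then so is $\mathcal{C}'$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), it suffices to show that $\omega_{\mathcal{C}'/B}$ has positive degree on each contracted component $D$ of a geometric fiber. This degree is $2p_a(D) - 2 + m$, where $m$ is the number of points in which $D$ meets the other components. By stability, it is positive unless $p_a(D) = 1$ and $m = 0$. In that case, $D$ is a proper connected component of the fiber. So over the completed strict henselization of $B$, it extends to an open and closed subscheme of $\mathcal{C}'$ which is proper and flat over the base. The pullback of an ample line bundle on $\mathcal{C}$ has degree $0$ on all fibers of this subscheme. This is impossible, since $\mathcal{C}'_K = \mathcal{C}_K$.

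For (2), near a node, $\mathcal{C}'$ is \'etale locally given by an equation $uv = a$, where $a$ is a local function on $B$. Since $\mathcal{C}'_K$ is smooth over $B_K$, the function $a$ is invertible on the generic fiber, so it is a section of the log structure. Hence $\mathcal{C}' \rightarrow B$ is log smooth for the log structures defined by the special fibers (see \cite[Exp.~VI, Prop.~1.9]{ilo} or \cite[App.~C]{zavyalov}).
\end{proof}

We will also need two results which improve a log smooth model without changing its generic fiber.

\begin{thm}[Gabber; {\cite[Exp.~X, Thm.~1.1]{ilo}}] \label{thm:gabber}
Let $Z$ be a log smooth model with an $\cO_K$-linear action of a finite group $G$. Suppose that $G$ acts freely on $Z_K$, and that the stabilizer of every geometric point of $Z_k$ has order prime to $p$. Then there is a $G$-equivariant modification $Z' \rightarrow Z$ such that $Z'/G$ is a log smooth model.
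\end{thm}

The morphism used in \textit{loc. cit.} is a tower of normalized blow-ups whose centers lie over the union of the logarithmic boundary and the locus where $G$ does not act freely (\cite[Exp.~VIII, Thm.~5.6.1]{ilo}). In our situation this union is $Z_k$, so the morphism is a modification in our sense.

\begin{thm}[\cite{kkms}, \cite{saito}] \label{thm:kkms}
Let $Z$ be a log smooth model. Then for some finite extension $K'/K$, the model $Z_{\cO_{K'}}$ has a strictly semistable modification.
\end{thm}

For the strict form stated here, one first applies the log blow-up of \cite[Thm.~5.10]{niziol} and then the subdivisions of \cite{kkms}, as in the proof of the last assertion of the main theorem of \cite{zavyalov}.

\section{Semistable reduction up to homotopy} \label{sec:proof}

This section is devoted to the proof of Theorem~\ref{thm:main}. We begin by reducing to the affinoid case.

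\begin{prop} \label{prop:affinoid}
Let $X$ be a quasi-compact and quasi-separated rigid space over $K$. Then for some $m$, there is an affinoid open subspace $P \subset X \times \bA^{m, \an}$ such that $P \rightarrow X$ is a polydisc bundle.
\end{prop}

\begin{proof}
Choose a formal model $\fX$ and a finite affine open covering $\fX = \bigcup_i \fU_i$. Let $\mathcal{I}_i$ be a coherent ideal containing $\pi$ whose zero locus is $\fX \smallsetminus \fU_i$. Let $b\colon \fX_1 \rightarrow \fX$ be the admissible blow-up of $\prod_i \mathcal{I}_i$. Then each $\mathcal{J}_i \coloneqq \mathcal{I}_i \cO_{\fX_1}$ is invertible, and $\mathcal{L} \coloneqq \prod_i \mathcal{J}_i$ is $b$-ample. The canonical section $\sigma_i$ of $\mathcal{J}_i^{-1}$ has non-vanishing locus $b^{-1}(\fU_i)$.

Since $\mathcal{L}$ is ample on $b^{-1}(\fU_i)_k$, this scheme is covered by finitely many affine open subschemes, each of which is the non-vanishing locus of a section $t$ of a power of $\mathcal{L}$. For $e$ large, $t\sigma_i^e$ extends to $\fX_{1, k}$. Multiplying the extension once more by $\sigma_i$ gives a section with the same non-vanishing locus as $t$. In this way, we obtain line bundles $\mathcal{L}_1, \ldots, \mathcal{L}_m$ on $\fX_1$ and sections
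\[
s_j \in H^0(\fX_{1, k}, \mathcal{L}_j)
\]
whose non-vanishing loci are affine and cover $\fX_{1, k}$. Each $\mathcal{L}_j$ is a product of powers of the $\mathcal{J}_i$, so it is trivial on $X$.

Let $\mathfrak{V} \rightarrow \fX_1$ be the formal vector bundle with sheaf of sections $\bigoplus_j \mathcal{L}_j^{-1}$. On its special fiber, we have the surjective linear form $s(a) = \sum_j a_j s_j$. The closed subscheme $J \coloneqq \{s(a) = 1\}$ of $\mathfrak{V}_k$ is affine over $\fX_{1, k}$. The global functions $a_j s_j$ on $J$ have sum $1$, and their non-vanishing loci are affine. Thus $J$ is an affine scheme.

Locally on $\fX_1$, lift $s$ to a linear form $\tilde{s}$ on $\mathfrak{V}$, and consider
\[
\{(a, c) \in \mathfrak{V} \times \widehat{\bA}^1 : \tilde{s}(a) + \pi c = 1\}.
\]
Any other lift is $\tilde{s} + \pi u$ for a unique linear form $u$. So these formal schemes glue, via $c \mapsto c - u(a)$, to a formal scheme $\mathfrak{P} \rightarrow \fX_1$. As $\tilde{s}$ is surjective, $\mathfrak{P}$ is Zariski locally a formal affine $m$-space over $\fX_1$. Its special fiber is an $\bA^1$-bundle over $J$ and hence is affine. Therefore $\mathfrak{P}$ is an affine formal scheme, and $P \coloneqq \mathfrak{P}_{\eta}$ is an affinoid polydisc bundle over $X$. Finally, $P$ is the open subspace $\{|\tilde{s}(a) - 1| \leq |\pi|\}$ of $\mathfrak{V}_{\eta}$, and $\mathfrak{V}_{\eta}$ is open in $X \times \bA^{m, \an}$ because the $\mathcal{L}_j$ are trivial on $X$.
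\end{proof}

Over an affine base, the local coverings in Theorem~\ref{thm:temkin} (2) can be replaced by a single free cover. This rests on the following lemma.

\begin{lem} \label{lem:split}
Let $B$ be an affine model. Let $\{V_i\}$ be an open covering of $B^{\rig}$, and let $W_i \rightarrow V_i$ be finite \'etale surjections. Then, after shrinking $B$, there is a free $H$-cover $B' \rightarrow B$ for some finite group $H$ such that every point of $B'^{\rig}$ has an open neighborhood on which the morphism to $B^{\rig}$ lifts to some $W_i$.
\end{lem}

\begin{proof}
Let $x \in V_i$, and let $F/\mathcal{H}(x)$ be the finite extension given by a point of $W_i$ above $x$. The fraction field of the image of $\cO(B)$ is dense in $\mathcal{H}(x)$. By Krasner's lemma, $F$ has a generator whose minimal polynomial has coefficients in this fraction field. After multiplying the generator by a common denominator, we may assume that its minimal polynomial is the image of a monic polynomial $f \in \cO(B)[T]$. Let $\alpha_1, \ldots, \alpha_d$ be its roots in an algebraic closure of $\mathcal{H}(x)$.

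Choose $e \geq 1$ such that $|\pi|^{e/d} < |\alpha_j - \alpha_l|$ for all $j \neq l$. Let $q$ be a power of $p$ divisible by $\pi^{e+1}$, and set
\[
g_x(T) \coloneqq f(T^q) + \pi^e T \in \cO(B)[T].
\]
This polynomial is monic, and $g_x' \in \pi^e(1 + \pi\cO(B)[T])$. Up to sign, its discriminant is therefore a power of $\pi$ times an element of $1 + \pi\cO(B)$. In particular, if $B_x \coloneqq \Spec \cO(B)[T]/(g_x)$, then $B_x^{\rig} \rightarrow B^{\rig}$ is finite \'etale.

Let $y \in B_x^{\rig}$ lie above $x$, and let $\tau \in \mathcal{H}(y)$ be the value of $T$. Since $|\tau| \leq 1$, we have
\[
\prod_j |\tau^q - \alpha_j| = |\pi^e \tau| \leq |\pi|^e.
\]
So $|\tau^q - \alpha_j| \leq |\pi|^{e/d}$ for some $j$, and Krasner's lemma gives $\alpha_j \in \mathcal{H}(y)$. Thus the pullback of $W_i$ has a section over $\mathcal{H}(y)$. The local ring at $y$ and the field $\mathcal{H}(y)$ have the same finite \'etale algebras (cf. \cite[Lem.~2.4.17]{kedlaya-liu}), so this section extends to a neighborhood of $y$. Since finite morphisms are closed, $x$ has an open neighborhood $\Omega_x$ such that the morphism $B_x^{\rig} \rightarrow B^{\rig}$ lifts to $W_i$ near every point above $\Omega_x$.

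Finitely many $\Omega_{x_1}, \ldots, \Omega_{x_s}$ cover $B^{\rig}$. Shrink $B$ so that the discriminants of the $g_{x_l}$ are invertible on $B_K$. The universal splitting algebra of a monic polynomial of degree $D$ is free of rank $D!$, and it is a torsor under the symmetric group on $D$ letters wherever the discriminant is invertible. So the tensor product of the splitting algebras of $g_{x_1}, \ldots, g_{x_s}$ defines a free cover $B' \rightarrow B$. It factors through each $B_{x_l}$, and thus has the required property.
\end{proof}

\begin{lem} \label{lem:curve}
Let $B_0$ be an affine model, let $\mathcal{B}_0 \rightarrow B_0$ be a modification, and let $\mathcal{C} \rightarrow \mathcal{B}_0$ be a relative curve. Then, after shrinking $B_0$, there exist a free cover $B \rightarrow B_0$ and a modification $\mathcal{B} \rightarrow B \times_{B_0} \mathcal{B}_0$ such that $\mathcal{C} \times_{\mathcal{B}_0} \mathcal{B}$ has a stable modification.
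\end{lem}

\begin{proof}
After modifying $\mathcal{B}_0$, we have an open covering $\mathcal{B}_0 = \bigcup_i V_i$ and morphisms $W_i \rightarrow V_i$ as in Theorem~\ref{thm:temkin} (2). Apply Lemma~\ref{lem:split} to the morphisms $W_i^{\rig} \rightarrow V_i^{\rig}$. We obtain a free cover $B \rightarrow B_0$ and a finite covering of $B^{\rig}$ by quasi-compact open subspaces, each of which lifts to some $W_i^{\rig}$. Choose a normal modification $\mathcal{B}$ of $B \times_{B_0} \mathcal{B}_0$ on which these subspaces come from open formal subschemes.

Let $b \in \mathcal{B}_k$. For some $i$, the point $b$ has an affine open neighborhood $\Spec R$ mapping to $V_i$ such that the finite $R$-scheme $W_i \times_{V_i} \Spec R$ has a point over $\widehat{R}[\pi^{-1}]$. Here $\widehat{R}$ is the $\pi$-adic completion, which is normal since $R$ is normal and excellent. So this point is defined over $\widehat{R}$. By Artin approximation (\cite[Thm.~1.10]{artin}), some affine \'etale neighborhood of $b$ lifts to $W_i$. Hence the pullback of $\mathcal{C}$ to this neighborhood has a stable modification. Over $\mathcal{B}_K$, the curve is smooth and is its own stable modification.

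We have shown that a stable modification exists \'etale locally on $\mathcal{B}$. Schemes \'etale over $\mathcal{B}$ are normal, so Theorem~\ref{thm:temkin} (1) equips these local modifications with a descent datum. The datum is compatible with the dualizing sheaves, and is therefore effective by Lemma~\ref{lem:stable} (1).
\end{proof}

\begin{prop} \label{prop:cover}
Let $S$ be an affine model with a morphism $\nu\colon S \rightarrow \bA^n_{\cO_K}$ such that $\nu_K$ is \'etale. Let $\Gamma$ be a finite group acting on $S$ over $\bA^n_{\cO_K}$, and let $\mathcal{S} \rightarrow S$ be a modification. Then, after shrinking $\bA^n_{\cO_K}$ (and hence $S$), there exist
\begin{itemize}
\item a finite extension $K'/K$ and a free $H$-cover $Y \rightarrow S_{\cO_{K'}}$ for some finite group $H$;
\item an action of $\Gamma$ on $Y$ which commutes with $H$ and lifts the action on $S_{\cO_{K'}}$;
\item a $(\Gamma \times H)$-equivariant modification $\mathcal{Y} \rightarrow Y$,
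\end{itemize}
such that $\mathcal{Y}$ is log smooth over $\cO_{K'}$ and $\mathcal{Y} \rightarrow S$ factors through $\mathcal{S}$.
\end{prop}

\begin{proof}
We use induction on $n$. If $n = 0$, choose $K'$ which splits the finite \'etale $K$-scheme $S_K$. Let $H$ be trivial, and let $\mathcal{Y}$ be the normalization of $Y = S_{\cO_{K'}}$. This is a disjoint union of copies of $\Spec \cO_{K'}$ and $\Spec K'$. So it is smooth over $\cO_{K'}$, and it maps to $\mathcal{S}$ by the valuative criterion.

Let $n \geq 1$. Replacing $\mathcal{S}$ by the closure of $S_K$ in the fiber product of its $\Gamma$-translates, we may assume that $\Gamma$ acts on $\mathcal{S}$. Composing $\nu$ with a coordinate projection gives a $\Gamma$-invariant morphism
\[
\mathcal{S} \rightarrow B_0 \coloneqq \bA^{n-1}_{\cO_K},
\]
which is smooth of relative dimension $1$ on generic fibers. By the flattening theorem (\cite[Thm.~5.2.2]{raynaud-gruson}), there is a modification $\mathcal{B}_0 \rightarrow B_0$ such that the schematic closure $\mathcal{C}$ of the generic fiber in $\mathcal{S} \times_{B_0} \mathcal{B}_0$ is flat over $\mathcal{B}_0$. By flatness and the dimension formula, the fibers of $\mathcal{C} \rightarrow \mathcal{B}_0$ have pure dimension $1$, so this is a relative curve.

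Lemma~\ref{lem:curve} gives a free $H_1$-cover $B \rightarrow B_0$ and a modification $\mathcal{B} \rightarrow B$ over which $\mathcal{C}$ acquires a stable modification. The morphism $B \rightarrow \bA^{n-1}_{\cO_K}$ is $H_1$-invariant and \'etale on generic fibers. So the induction hypothesis applies to $(B, H_1, \mathcal{B})$. After shrinking $B_0$, it gives a finite extension $K'$, a free $H_2$-cover $B' \rightarrow B_{\cO_{K'}}$, and a log smooth modification $\mathcal{B}' \rightarrow B'$ which maps to $\mathcal{B}$ and is equivariant for $H \coloneqq H_1 \times H_2$. Every shrinking used so far is a shrinking of $\bA^{n-1}_{\cO_K}$, and so induces one of $\bA^n_{\cO_K}$.

The composite $B' \rightarrow B_{0, \cO_{K'}}$ is a free $H$-cover. Hence
\[
Y \coloneqq S \times_{B_0} B'
\]
is a free $H$-cover of $S_{\cO_{K'}}$, on which $\Gamma$ acts through the first factor. The relative curve $\mathcal{C}_1 \coloneqq \mathcal{C} \times_{\mathcal{B}_0} \mathcal{B}'$ is flat over $\cO_{K'}$, so it is the schematic closure of the generic fiber in $\mathcal{S} \times_{B_0} \mathcal{B}'$. It follows that $\mathcal{C}_1 \rightarrow Y$ is a $(\Gamma \times H)$-equivariant modification, and that $\mathcal{C}_1$ maps to $\mathcal{S}$.

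By base change from $\mathcal{B}$, the curve $\mathcal{C}_1$ has a stable modification $\mathcal{Y}$. By Lemma~\ref{lem:stable}, $\mathcal{Y}$ is log smooth and is a modification of $Y$. Since $\mathcal{B}'$ is normal, Theorem~\ref{thm:temkin} (1) shows that the action of $\Gamma \times H$ on $\mathcal{C}_1 \rightarrow \mathcal{B}'$ lifts uniquely to $\mathcal{Y}$.
\end{proof}

Now let $X$ and $\fX$ be as in Theorem~\ref{thm:main}. Our first polydisc bundle is the morphism $P \rightarrow X$ of Proposition~\ref{prop:affinoid}. Since $P$ is a smooth affinoid, Elkik's algebraization theorem (\cite[Thm.~7]{elkik}) gives an affine model $S$ with $S^{\rig} \cong P$.

The purpose of the second bundle is to provide \'etale coordinates. Choose a closed immersion $S \subset \bA^n_{\cO_K}$. The tangent bundle $T$ of $S_K$ is a subbundle of $S_K \times \bA^n$, and it has a complement $E$ because $S_K$ is affine. Let $N$ be the schematic closure of $E$ in $S \times \bA^n$. This is an affine model with $N_K = E$.

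\begin{lem} \label{lem:coordinates}
After shrinking $N$, there is a morphism $\nu\colon N \rightarrow \bA^n_{\cO_K}$ such that $\nu_K$ is \'etale.
\end{lem}

\begin{proof}
The morphism $E \rightarrow \bA^n_K$ given by $(x, v) \mapsto x + v$ is \'etale along the zero section. So there is $\Phi \in \cO(S_K)[v_1, \ldots, v_n]$ with constant term $1$ which vanishes on its non-\'etale locus. For $e$ large, $\Phi(x, \pi^e v)$ lies in $1 + \pi\cO(S)[v_1, \ldots, v_n]$. Invert this function on $N$, and set $\nu(x, v) \coloneqq x + \pi^e v$.
\end{proof}

By closing up the graph of the classifying map to a product of Grassmannians, we find a modification $\widetilde{S} \rightarrow S$ over which $T$ and $E$ extend to subbundles $\mathcal{T}$ and $\mathcal{E}$ of $\widetilde{S} \times \bA^n$. After a further modification, $P \rightarrow X$ extends to a morphism from the completion of $\widetilde{S}$ to $\fX$. The total space $\mathcal{E}$, restricted to $N$ after each shrinking, is a modification of $N$. Set
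\[
P_1 \coloneqq (\mathcal{E} \times_{\widetilde{S}} \mathcal{T})^{\rig} = N^{\rig} \times_P \mathcal{T}^{\rig}.
\]
Then $P_1 \rightarrow P$ is our second polydisc bundle. Since $E \oplus T$ is the trivial bundle of rank $n$, the space $P_1$ is open in $P \times \bA^{n, \an}$. It is affinoid, because $N^{\rig}$ and $\mathcal{T}^{\rig}$ are Zariski closed in $P \times \bB^n$.

Let $N_1 \rightarrow N$ be any free $\Gamma$-cover, defined after shrinking $N$. The trivial cover suffices for Theorem~\ref{thm:main}, and we will make a different choice in \S\ref{sec:monodromy}. Apply Proposition~\ref{prop:cover} to $N_1$, with the morphism induced by $\nu$, the group $\Gamma$, and the modification $\mathcal{E} \times_N N_1$. Replace $K$ by the resulting finite extension, and put $G \coloneqq \Gamma \times H$. We obtain a free $G$-cover $Y \rightarrow N$ which factors through $N_1$, and a $G$-equivariant log smooth modification $\mathcal{Y} \rightarrow Y$ which maps to $\widetilde{S}$. The morphism $\mathcal{Y} \rightarrow \widetilde{S}$ is $G$-invariant, since it is so on the generic fiber. Thus
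\[
\mathcal{Y}_1 \coloneqq \mathcal{Y} \times_{\widetilde{S}} \mathcal{T}
\]
is a log smooth model with an action of $G$ which is free on the generic fiber. Moreover, $Y_1 \coloneqq \mathcal{Y}_1^{\rig}$ is a $G$-torsor over $P_1$, and $\cO(Y_1)$ is a free $\cO(P_1)$-module.

The stabilizers on the special fiber of $\mathcal{Y}_1$ may have order divisible by $p$. To remove this wild inertia, consider
\[
\Delta \coloneqq \Spec \cO_K[c, (a_g)_{g \in G}] \Big/ \Bigl( \sum_{g \in G} a_g + \pi c - 1 \Bigr),
\]
where $G$ fixes $c$ and permutes the coordinates $a_g$ by translation.

\begin{lem} \label{lem:delta}
The $\cO_K$-scheme $\Delta$ is isomorphic to $\bA^{|G|}_{\cO_K}$, and $\Delta_K$ is $G$-equivariantly isomorphic to the regular representation of $G$. The stabilizer of every geometric point of $\Delta_k$ has order prime to $p$.
\end{lem}

\begin{proof}
For the first assertion, eliminate one of the $a_g$. For the second, eliminate $c$. Suppose a subgroup $I \subset G$ fixes a geometric point of $\Delta_k$. The coordinates $a_g$ of this point are then constant on the $I$-orbits in $G$, each of which has $|I|$ elements. So
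\[
1 = \sum_{g \in G} a_g = |I| \sum_{g \in I \backslash G} a_g
\]
in a field of characteristic $p$. Hence $p \nmid |I|$.
\end{proof}

Let $Z \coloneqq \mathcal{Y}_1 \times_{\cO_K} \Delta$ with the diagonal action of $G$, and define
\begin{equation} \label{eq:Xprime}
X' \coloneqq Z^{\rig}/G = (Y_1 \times \Delta^{\rig})/G.
\end{equation}
This is the quotient of an affinoid by a free action of a finite group, so it is an affinoid. The base change of $X' \rightarrow P_1$ along the finite \'etale covering $Y_1 \rightarrow P_1$ is
\[
Y_1 \times \Delta^{\rig} \cong Y_1 \times \bB^{|G|}.
\]
Thus $X' \rightarrow P_1$ is our third polydisc bundle.

The space $X'$ is open in the vector bundle $(Y_1 \times \Delta_K^{\an})/G$ over $P_1$. This bundle is trivial, since its module of sections is
\[
(\cO(Y_1) \otimes_K K[G])^G \cong \cO(Y_1).
\]
We therefore have open immersions
\[
X' \subset P_1 \times \bA^{|G|, \an} \subset P \times \bA^{n + |G|, \an} \subset X \times \bA^{r, \an},
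\]
where $r = m + n + |G|$. The coordinates are bounded on the affinoid $X'$, so after rescaling them we have $X' \subset X \times \bB^r$. This proves (1), and these properties persist under any further finite extension of $K$.

It remains to construct the semistable model. The model $Z$ is smooth over $\mathcal{Y}_1$, so it is log smooth. The group $G$ acts freely on $Z_K$ because it acts freely on the first factor. The stabilizers on $Z_k$ have order prime to $p$ because this holds on the second factor, by Lemma~\ref{lem:delta}. Hence Theorem~\ref{thm:gabber} gives an equivariant modification $Z' \rightarrow Z$ such that $Z'/G$ is log smooth. The morphism $Z' \rightarrow Z'/G$ is finite and is a $G$-torsor on generic fibers, so
\[
(Z'/G)^{\rig} = Z'^{\rig}/G = Z^{\rig}/G = X'.
\]
By Theorem~\ref{thm:kkms}, after one more finite extension of $K$, the model $Z'/G$ has a strictly semistable modification. Its completion $\fX'$ is a strictly semistable formal model of $X'$. Finally, the $G$-invariant morphism $Z' \rightarrow \widetilde{S}$ factors through $Z'/G$, and so induces a morphism $\fX' \rightarrow \fX$ extending the projection. Theorem~\ref{thm:main} follows.

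\section{De Rham local systems} \label{sec:monodromy}

We now deduce Theorem~\ref{thm:monodromy}. Call a local system \textit{pointwise semistable} if its fiber at every classical point is a semistable Galois representation. We use the following results.

\begin{thm}[{\cite[Thm.~1.4]{du}}] \label{thm:du}
Let $\bL$ be a de Rham local system on a smooth rigid space $X$ over $K$. Then every point of $X$ has an open neighborhood $V$ with a finite \'etale surjection $W \rightarrow V$ such that $\bL|_W$ is pointwise semistable.
\end{thm}

\begin{thm}[{\cite[Thm.~1.1]{guo-yang}, \cite{dlms}}] \label{thm:pointwise}
Let $\fU$ be a semistable formal scheme over $\cO_K$. A pointwise semistable $\mathbf{Z}_p$-local system on $\fU_{\eta}$ is semistable. Every semistable $\mathbf{Z}_p$-local system on $\fU_{\eta}$ is the \'etale realization of an analytic log prismatic $F$-crystal on $\fU$.
\end{thm}

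Keep the notation of \S\ref{sec:proof}. Pull back the coverings of Theorem~\ref{thm:du} along $N^{\rig} \rightarrow X$, and apply Lemma~\ref{lem:split}. This gives a free cover $N_1 \rightarrow N$ such that $\bL$ is pointwise semistable on $N_1^{\rig}$. We carry out the construction of \S\ref{sec:proof} with this choice of $N_1$, and base change everything to the final field $K'$. Then $\bL$ is pointwise semistable on $Y_1 \times \Delta^{\rig}$, since this space maps to $N_1^{\rig}$ over $X$.

Let $x$ be a classical point of $X'$, and let $z$ be a point of $Y_1 \times \Delta^{\rig}$ above it. By (\ref{eq:Xprime}), the extension $\mathcal{H}(z)/\mathcal{H}(x)$ is Galois, and its group is the stabilizer of $z$ in $G$. The inertia subgroup $I_z$ acts trivially on the residue field of $\mathcal{H}(z)$. So it fixes the geometric point of the special fiber of $\Delta$ to which $z$ specializes. By Lemma~\ref{lem:delta}, $I_z$ has order prime to $p$. Since $\bL_z$ is semistable, this proves (1).

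For (2), let $\Delta^{\circ} \subset \Delta$ be the open subscheme on which the $G$-invariant function
\[
\delta \coloneqq \prod_{g \neq h} (a_g - a_h)
\]
is invertible. No factor of $\delta$ vanishes identically on the special fiber of $\Delta$. So $\Delta^{\circ}$ is smooth with non-empty geometrically irreducible special fiber, and $\Delta^{\circ, \rig}$ is non-empty and geometrically connected. The function $\delta$ descends to $\fX'$. Let $\fU \subset \fX'$ be its non-vanishing locus, so that
\[
U = \fU_{\eta} = (Y_1 \times \Delta^{\circ, \rig})/G.
\]

Each of the morphisms $U \rightarrow P_1 \rightarrow P \rightarrow X_{K'}$ is, \'etale locally on its target, the projection from a product with a non-empty geometrically connected affinoid. Hence their composite $\rho$ is surjective, and $\mathcal{F} \rightarrow \rho_* \rho^* \mathcal{F}$ is an isomorphism for every finite locally constant \'etale sheaf $\mathcal{F}$. Applying this to $\mathcal{H}om(\bL_1, \bL_2)/p^j$ for all $j$, we see that $\rho^*$ is fully faithful on $\mathbf{Z}_p$-local systems.

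The group $G$ acts freely on the special fiber of $\Delta^{\circ}$, since the coordinates $a_g$ are pairwise distinct there. So for a classical point $x \in U$, the group $I_z$ is trivial and $\mathcal{H}(z)/\mathcal{H}(x)$ is unramified. Semistability descends along unramified extensions, so $\bL|_U$ is pointwise semistable. Theorem~\ref{thm:pointwise} now gives the remaining assertions of Theorem~\ref{thm:monodromy}.

\end{document}
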